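\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cX}{\mathcal X}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fsp}{\mathfrak{sp}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\pr}{pr}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
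\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title[The nonabelian Kontsevich--Zorich spectrum]{Simplicity of the nonabelian Kontsevich--Zorich spectrum and invariant tensors on character varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37D25, 37H15, 32G15, 14D07, 57K20}
\keywords{character varieties, Teichm\"uller flow, Lyapunov exponents, flat sections, Higgs sections}

\begin{document}
\begin{abstract}
We prove that the Teichm\"uller flow, lifted to the bundle of character varieties of a compact simple Lie group, has simple and nonzero Lyapunov exponents along the fibers. This holds over the principal stratum of quadratic differentials in every genus $g\ge2$, and over all non-hyperelliptic components of strata of Abelian differentials for $g\ge5$. The proof turns flat sections into Higgs sections by integrating a Bochner identity against an invariant measure. We also determine the measurable tensors on a character variety that are invariant under the mapping class group. This proves Goldman's conjecture on invariant differential forms. It also shows that Andersen's conjecture on invariant differential operators holds exactly when the center of the group has dimension at most one.
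\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $\Sigma$ be a closed oriented surface of genus $g\ge2$, with fundamental group $\pi$ and mapping class group $\Mod$. Let $G$ be a compact connected Lie group. Fix a connected component of $\Hom(\pi,G)/G$, and let $\cX$ be its open subset of representations whose centralizer is the center of $G$. This is a symplectic manifold of finite volume $\nu$, with tangent spaces $E_\rho=H^1(\pi,\fg_\rho)$. The group $\Mod$ preserves $\nu$, and it acts ergodically by theorems of Goldman \cite{Gol97} and Pickrell--Xia \cite{PX}. Our subject is the derivative of this action.

For $G=\mathrm U(1)$ the derivative is the action on $H^1(\Sigma,\RR)$, and its suspension over the Teichm\"uller flow is the Kontsevich--Zorich cocycle. Over strata of Abelian differentials, Forni \cite{For} proved that this cocycle has no zero exponent. Avila and Viana \cite{AV} proved that its spectrum is simple, as Kontsevich and Zorich had conjectured.

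For general $G$, the Teichm\"uller flow lifts to a flat bundle with fiber $\cX$. The lift appears in \cite[\S2.3]{Gol06}, and its mixing properties are studied in \cite{FG}. We call its derivative along the fibers the \emph{nonabelian Kontsevich--Zorich cocycle}. Forni, Goldman, Lawton and Matheus \cite{FGLM} recently investigated the infinitesimal dynamics of certain Veech groups for $G=\mathrm{SU}(2)$. We know of no earlier analogue of the theorems of Forni and Avila--Viana for a nonabelian $G$. Our main result is such an analogue.

\begin{theorem}[Proposition \ref{prop:positive} and Theorem \ref{thm:flow}]\label{thm:A}
Let $G$ be simple, and put $n=(g-1)\dim G$. Let $\cQ$ be a connected component of a stratum of holomorphic Abelian or quadratic differentials of genus $g$, with an $\SL_2(\RR)$-invariant probability measure $m$. Write $\pm\chi_1,\dots,\pm\chi_n$, with $\chi_1\ge\dots\ge\chi_n\ge0$, for the exponents of the nonabelian Kontsevich--Zorich cocycle.
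\begin{enumerate}[label=(\roman*)]
\item At $m\times\nu$-almost every point, $\chi_1>0$.
\item If $m$ is the Masur--Veech measure and the monodromy group of $\cQ$ has finite index in $\Mod$, then almost everywhere
\[
1>\chi_1>\chi_2>\dots>\chi_n>0 .
\]
\end{enumerate}
\end{theorem}
The principal stratum of quadratic differentials has monodromy group $\Mod$. For $g\ge5$, every non-hyperelliptic component of a stratum of Abelian differentials has monodromy of finite index, by Calderon--Salter \cite{CS}. For other measures, such as those on Teichm\"uller curves, we prove only (i).

Unlike in the abelian case, the cocycle does not come from a linear representation of $\Mod$, because it depends on the moving point $\rho$. The role of a Zariski closure is played by the measurable invariant tensors. Goldman conjectured that the invariant measurable differential forms on $\cX$ are generated by the symplectic forms $\omega_B$ attached to the invariant symmetric bilinear forms $B$ on $\fg$ \cite[Conj.~2.2]{Gol06}. Andersen conjectured that every invariant differential operator is a scalar \cite[Conj.~2.3]{Gol06}. We settle both conjectures, for which we know no earlier solution.

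Write $\fg=\fz\oplus\fg_1\oplus\dots\oplus\fg_p$ as the sum of its center and its simple ideals. Put $E_0=H^1(\Sigma,\RR)\otimes\fz$ and $E_i=H^1(\pi,\fg_{i,\rho})$, and let
\[
\fs_\rho:=\fsp(H^1(\Sigma,\RR))\oplus\fsp(E_{1,\rho})\oplus\dots\oplus\fsp(E_{p,\rho}).
\]
\begin{theorem}[Theorem \ref{thm:hull}, Corollary \ref{cor:goldman}, and Example \ref{ex:center}]\label{thm:B}
Let $G$ be compact and connected. A measurable subbundle of $E^{\otimes k}$ that is invariant under a subgroup of finite index in $\Mod$ is preserved by $\fs_\rho$ at almost every $\rho$. Consequently:
\begin{enumerate}[label=(\roman*)]
\item every $\Mod$-invariant measurable differential form on $\cX$ is a polynomial in the forms $\omega_B$ with constant coefficients;
\item all $\Mod$-invariant differential operators on $\cX$ are scalars if and only if $\dim\fz\le1$.
\end{enumerate}
\end{theorem}

Theorem \ref{thm:B} is proved with Dehn twists, and a typical Teichm\"uller disc is preserved by no Dehn twist. To reach the flow we use an idea of Li and Sheng \cite{LS}. For sections of a nonlinear harmonic bundle they prove a Bochner--Kodaira--Nakano identity whose only remaining term is exact. Integrating it over a compact base shows that flat sections and flat sub-fibrations are Higgs \cite[Ths.~1.8 and 1.11, Cor.~1.9]{LS}. We apply this identity to Grassmann bundles over Teichm\"uller discs, and we integrate it against $m\times\nu$ instead.

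\begin{theorem}[Theorems \ref{thm:higgs} and \ref{thm:generate}]\label{thm:C}
Let $G$ be simple, and let $\fm_{q,\rho}\subset\fsp(E_\rho)$ be the Lie algebra generated by the real components of the Higgs field of $E_\rho$ along the Teichm\"uller disc of $q$. Every $\SL_2(\RR)$-invariant measurable subbundle of $E^{\otimes k}$ is preserved by $\fm_{q,\rho}$ almost everywhere. Under the hypotheses of Theorem \ref{thm:A}\,(ii), $\fm_{q,\rho}=\fsp(E_\rho)$ almost everywhere.
\end{theorem}
The gain is that $\fm_{q,\rho}$ is real-analytic, whereas the invariant subbundles are only measurable. We differentiate it transversally to the discs and apply the first assertion to the derivative. This shows that $\fm_{q,\rho}$ does not depend on $q$, so that Theorem \ref{thm:B} applies to it.

Theorem \ref{thm:B} also gives simplicity for random walks.
\begin{theorem}[Theorem \ref{thm:walk}]
Let $G$ be simple. Let $\mu$ be a probability measure on $\Mod$ with finite first moment for the Teichm\"uller metric, whose support generates a subgroup of finite index as a semigroup. Then the Lyapunov exponents of the $\mu$-random walk on $(\cX,\nu)$ are simple and nonzero almost everywhere.
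\end{theorem}

Several steps have predecessors. For the classical cocycle, Hodge-theoretic rigidity of invariant subbundles comes from Forni \cite{For}, Eskin--Mirzakhani \cite{EM} and Filip \cite{Fil}. The comparison of the $\SL_2(\RR)$-action with the monodromy, by splitting off the tautological plane, is modeled on Eskin--Filip--Wright \cite{EFW}. The torus actions attached to Dehn twists are those of \cite{Gol97,PX}. At representations with finite image, Landesman and Litt \cite{LL} proved big monodromy for twisted cohomology in large genus. Section \ref{sec:lyap} adapts the arguments of Guivarc'h--Raugi \cite{GR} and Gol'dsheid--Margulis \cite{GM}. General criteria of this kind are due to Bader and Furman \cite{BF}, and we prove the version that we need.
\smallskip

Section \ref{sec:calc} sets up the harmonic bundles over Teichm\"uller discs and passes from flat to Higgs subbundles. Section \ref{sec:mod} proves Theorem \ref{thm:B}. Section \ref{sec:discs} computes the Lie algebra of Higgs fields. Section \ref{sec:lyap} deduces simplicity.

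\section{Differential calculus along Teichm\"uller discs}\label{sec:calc}
This section introduces the bundles that we need and proves the identity on which the passage to the flow rests. A \emph{measurable subbundle} is a measurable family of linear subspaces, whose rank may vary. Its invariance is understood up to null sets.

\subsection{Character varieties}
Fix an invariant inner product on $\fg$. With the cup product it defines the symplectic form $\omega$ on $E=T\cX$ \cite{Gol84}. Let $R\subset\Hom(\pi,G)$ be the preimage of $\cX$. Both $R$ and $\cX$ are connected real-analytic manifolds, since $\cX$ is a Zariski open subset of an irreducible moduli space of principal bundles \cite{Ram}.

A \emph{geometric basis} of $\pi$ is the image of the standard generators $a_1,b_1,\dots,a_g,b_g$, with $\prod[a_i,b_i]=1$, under an orientation-preserving automorphism. Two simple closed curves that meet once can be oriented so that they form the first pair of such a basis.

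\begin{lemma}\label{lem:generic}
For every geometric basis, the map $R\to G^2$, $\rho\mapsto(\rho(a_1),\rho(b_1))$, pulls null sets back to null sets. In particular, almost every $\rho$ has dense image and sends each nonseparating simple curve to a topological generator of a maximal torus.
\end{lemma}
\begin{proof}
Every element of a compact simply connected group is a commutator. Using the second handle, we can therefore extend any pair in $G^2$ to a representation in the given component. Almost every pair generates a dense subgroup, and then the extension lies in $R$. So our analytic map has an image of full measure. Hence it is a submersion somewhere, and therefore almost everywhere.
\end{proof}

\subsection{Harmonic bundles}
Let $\cQ$ be a component of a stratum of unit area Abelian differentials, or of quadratic differentials that are not squares. Let $m$ be an $\SL_2(\RR)$-invariant probability measure on $\cQ$. Choose a component $\widetilde\cQ$ of the preimage of $\cQ$ in the space of marked differentials. Its stabilizer in $\Mod$ is the \emph{monodromy group}. Let $\Gamma$ be the intersection of this group with the level $3$ subgroup, so that $\Gamma$ acts freely. Passing to this finite cover does not affect Lyapunov exponents. Set
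\[
Y:=(\widetilde\cQ\times\cX)/\Gamma,
\]
with the probability measure $m_Y$ induced by $m\times\nu$. The group $\SL_2(\RR)$ acts on $Y$ through the first factor.

In the Abelian case, let $H$ be the first real cohomology of the surface, and let $H_{\mathrm{rel}}$ be the cohomology relative to the zeros. In the quadratic case, take the anti-invariant parts of these spaces on the orientation double cover. The action lifts to the following Euclidean bundles over $Y$:
\begin{enumerate}[label=(\alph*)]
\item $E$, with the Hodge metric, the action being the identity on each $E_\rho$;
\item the trivial bundle $\RR^2$, with the standard action and metric;
\item $N:=\ker(H_{\mathrm{rel}}\to H)$, on which the action is isometric;
\item the symplectic complement $H_0\subset H$ of the plane spanned by the flat forms $dx,dy$, with the Hodge metric.
\end{enumerate}
The action in (a) of $a_t=\operatorname{diag}(e^t,e^{-t})$ is the nonabelian Kontsevich--Zorich cocycle. Its metric is real-analytic on $\widetilde\cQ\times\cX$. Indeed, the space $H^0(C,\fg_\rho\otimes K_C)$ has constant dimension and depends holomorphically on the curve $C$ and on $\rho$ in a complex neighborhood of $R$.

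Along each orbit, the bundles (a), (b) and (d) are polarized real variations of Hodge structure of weight one over the disc $\SO(2)\backslash\SL_2(\RR)$; for (a) see \cite{Zuc}. Put $\xi_1=\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$ and $\xi_2=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. We also write $\xi_i$ for the derivative along $y\mapsto\exp(t\xi_i)y$. On $\SO(2)$-invariant functions, $\Delta=\xi_1^2+\xi_2^2$ is the Laplacian of the disc with curvature $-4$.

Trivialize one of the bundles along an orbit by the action, let $h$ be its metric, and define the self-adjoint operators
\[
S_i:=\tfrac12h^{-1}\xi_ih,\qquad i=1,2 .
\]
Up to sign, these are the components of $\theta+\bar\theta$, where $\theta$ is the Higgs field. The period map is holomorphic, hence harmonic. Therefore
\begin{equation}\label{eq:harm}
\xi_1S_1+\xi_2S_2=0,\qquad S_2=JS_1=-S_1J,
\end{equation}
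where $J$ is the Weil operator up to sign. On $N$ both $S_i$ vanish, on $\RR^2$ we have $S_i=\xi_i$, and on $E$ we have $S_i\in\fsp(E)$.

\begin{lemma}\label{lem:norm}
On $E$ we have $\|S_i\|\le1$. The inequality $\|S_i\|<1$ holds on $H_0$, and it holds on $E$ when $G$ is simple and $\rho$ has dense image.
\end{lemma}
\begin{proof}
By \eqref{eq:harm} it suffices to treat $S_1$. Let $\alpha=\alpha_xdx+\alpha_ydy$ be the harmonic representative of a class $u$, written in flat coordinates. After applying $a_t$, the energy of $\alpha$ is $\int e^{-2t}|\alpha_x|^2+e^{2t}|\alpha_y|^2$. Since $\alpha$ minimizes the energy at $t=0$,
\begin{equation}\label{eq:S}
h(S_1u,u)=\int|\alpha_y|^2-|\alpha_x|^2 .
\end{equation}
Thus $\|S_1\|\le1$. Equality forces one coefficient of some $\alpha\neq0$ to vanish, say $\alpha=f\,dy$. As $\alpha$ is closed and coclosed, $f$ is parallel on the orientation cover.

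For $H_0$ this makes $u$ a multiple of $[dy]$, which is excluded. For $E$ it gives a nonzero vector of $\fg$ fixed by a subgroup of index at most two in $\rho(\pi)$. Such a subgroup is dense in $G$, so this is impossible for simple $G$.
\end{proof}

\subsection{Flat subbundles are Higgs subbundles}
Let $F$ be a direct sum of some of the bundles (a)--(d). A \emph{tensor bundle} of $F$ is a direct sum of tensor products of its summands and their duals. The $S_i$ act on tensor bundles by derivations.

\begin{lemma}\label{lem:bkn}
Let $w\ne0$ be a flat section of a tensor bundle along an orbit, and let $\perp$ denote the component orthogonal to $w$. Then
\begin{equation}\label{eq:bkn}
\Delta\log|w|=\frac{2}{|w|^2}\sum_{i=1}^2|(S_iw)^\perp|^2 .
\end{equation}
\end{lemma}
\begin{proof}
We have $\xi_i\log|w|=h(S_iw,w)/|w|^2$. A second differentiation gives
\[
\xi_i^2\log|w|=\frac{h((\xi_iS_i)w,w)+2|S_iw|^2}{|w|^2}-\frac{2h(S_iw,w)^2}{|w|^4}.
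\]
Now sum over $i$ and use \eqref{eq:harm}.
\end{proof}
This is the $D^c$--$D$ identity of \cite[Th.~1.8]{LS} for the flat section $[w]$ of a projective bundle. The function $h(S_iw,w)/|w|^2$ is the comoment map.

For $y\in Y$, let $\fm^F_y\subset\End F_y$ be the Lie algebra generated by the operators $A^{-1}S_i(Ay)A$, for $A\in\SL_2(\RR)$ and $i=1,2$. We write $\fm=\fm^E$.

\begin{theorem}\label{thm:higgs}
Let $U$ be an $\SL_2(\RR)$-invariant measurable subbundle of a tensor bundle of $F$. Then $\fm^F_yU_y\subset U_y$ for almost every $y$.
\end{theorem}
\begin{proof}
By \cite[App.~B]{Zim} we may assume that $U$ is strictly invariant over an invariant set of full measure. Work on the invariant set where $U$ has a given rank $k\geq1$, and let $w$ span $\Lambda^kU$. The function $f:=h(S_1w,w)/|w|^2$ and the right-hand side $\Phi\geq0$ of \eqref{eq:bkn} do not depend on the choice of $w$. Both are bounded, by Lemma \ref{lem:norm}.

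Apply Green's formula on the ball of radius one in the disc through $y$. It equates the integral of $\Phi$ over the ball with a constant times $\int_{\SO(2)}f(a_1\kappa y)\,d\kappa$. Integrating in $y$ and using the invariance of $m_Y$, we get $\int\Phi\,dm_Y=c\int f\,dm_Y$ for a constant $c$. The rotation by a right angle preserves $m_Y$ and changes the sign of $f$. Hence $\Phi=0$ almost everywhere.

So the $S_i$ preserve the line $\RR w$, and therefore $U$, almost everywhere. By Fubini's theorem and continuity, they do so along the whole orbit of almost every point.
\end{proof}

The same identity bounds the exponents from below, as in the Kontsevich--Forni formula.
\begin{proposition}\label{prop:positive}
If $G$ is simple, then $\chi_1>0$ almost everywhere.
\end{proposition}
\begin{proof}
The set $Y'=\{\chi_1=0\}$ is invariant under $a_t$, hence under $\SL_2(\RR)$ by the Mautner phenomenon. Choose measurably a Lagrangian subspace of each $E_y$, and let $w$ be its volume vector. The orthogonal complement of a Lagrangian $L$ is $JL$. So \eqref{eq:bkn} and \eqref{eq:harm} give $\Delta\log|w|=\tr S_1^2$.

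For a ball of radius $r$, the ratio of area to circumference is $\frac12\tanh r$. Averaging Green's formula over $Y'$ yields
\[
\int_{Y'}\log\|\Lambda^na_t\|\,dm_Y\ \ge\ \frac12\int_0^t\tanh r\,dr\int_{Y'}\tr S_1^2\,dm_Y .
\]
The left-hand side is $o(t)$, so $S_1=0$ almost everywhere on $Y'$.

Now fix a point of $\widetilde\cQ$, with curve $C$ and quadratic differential $q$. Write $\alpha=\varphi+\bar\varphi$ with $\varphi\in H^0(C,\fg_\rho\otimes K_C)$. Then \eqref{eq:S} is a nonzero multiple of the real part of $\int_C\langle\varphi,\varphi\rangle\,\bar q/|q|$. This integral is a nonzero linear functional of the quadratic component of the Hitchin map. The Hitchin map is dominant on the cotangent bundle of the moduli space of stable bundles \cite{Hit,Fal}. Hence $S_1(q,\rho)\neq0$ for some $\rho$, and so for almost every $\rho$ by analyticity. Thus $Y'$ is null.
\end{proof}

\section{Invariant tensors of the mapping class group}\label{sec:mod}
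Throughout this section $G$ is any compact connected Lie group. We attach a nilpotent endomorphism of $E$ to each nonseparating curve. We then show that these endomorphisms preserve all invariant subbundles and generate a Lie algebra containing $\fs_\rho$.

\subsection{Twists}
Let $\gamma=a_1$ be the first element of a geometric basis. For $z$ in the centralizer of $\rho(a_1)$, let $z\cdot\rho$ be obtained by replacing $\rho(b_1)$ with $\rho(b_1)z$. The Dehn twist is $T_\gamma\rho=\rho(a_1)\cdot\rho$.

Suppose that $\rho(a_1)$ is regular, and let $\ft_\gamma$ be its centralizer in $\fg$. Differentiating in $z$ gives a map $\iota_\gamma:\ft_\gamma\to E_\rho$. Goldman's duality formula \cite{Gol86} reads
\begin{equation}\label{eq:dual}
\omega(\iota_\gamma x,u)=\pm\langle x,u(\gamma)\rangle
\end{equation}
for every cocycle $u$. The signs will play no role. It follows that $\iota_\gamma\ft_\gamma$ is isotropic, and that for $\delta=b_1$
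\begin{equation}\label{eq:pair}
\omega(\iota_\gamma x,\iota_\delta y)=\pm\langle x,y\rangle .
\end{equation}
For $v\in E$, write $v^2:=\omega(v,\cdot)v$. This identifies $\Sym^2E$ with $\fsp(E)$. Define
\[
\tau_\gamma(u):=\iota_\gamma\bigl(\pr_{\ft_\gamma}u(\gamma)\bigr),\qquad\text{so that}\qquad\tau_\gamma=\pm\sum_j(\iota_\gamma x_j)^2
\]
for any orthonormal basis $(x_j)$ of $\ft_\gamma$. Note that $\tau_\gamma\circ\tau_\gamma=0$.

\begin{lemma}\label{lem:shear}
If a measurable subbundle $U\subset E^{\otimes k}$ is invariant under a nontrivial power of $T_\gamma$, then $\tau_\gamma U\subset U$ almost everywhere.
\end{lemma}
\begin{proof}
Let $T$ be a maximal torus. Let $D\subset T$ be an open fundamental domain for the Weyl group, up to a null set, consisting of elements with centralizer $T$. On an open set of full measure we can write $\rho(\gamma)=\kappa\,e(\rho)\kappa^{-1}$ with $e(\rho)\in D$. Let $t\in T$ act by $\phi_t\rho=(\kappa t\kappa^{-1})\cdot\rho$. This action is smooth wherever $\rho$ and $\phi_t\rho$ lie in $\cX$. It preserves $e$, and its derivative commutes with $\tau_\gamma$.

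Since $T_\gamma^j\rho=\phi_{e(\rho)^j}\rho$, the chain rule gives
\[
d(T_\gamma^j)_\rho=d(\phi_t)_\rho\circ\exp(j\tau_\gamma),\qquad t=e(\rho)^j .
\]
Apply Lusin's theorem and Poincar\'e recurrence to the given power of $T_\gamma$. For almost every $\rho$ we obtain $j_l\to\infty$ such that $T_\gamma^{j_l}\rho\to\rho$ and $d(T_\gamma^{j_l})U_\rho\to U_\rho$. We may assume that $e(\rho)^{j_l}$ converges to some $t_0$, which then fixes $\rho$.

As $\tau_\gamma$ is nilpotent, $\exp(j\tau_\gamma)U_\rho$ converges to a $\tau_\gamma$-invariant subspace $U_\infty$. Hence $U_\rho=d\phi_{t_0}(U_\infty)$ is $\tau_\gamma$-invariant.
\end{proof}

\subsection{The Lie algebra generated by the twists}
For regular $a,b\in G$ with centralizers $\ft_a,\ft_b\subset\fg$, let $P(a,b):=\pr_{\ft_a}\pr_{\ft_b}\in\End\ft_a$. This operator is self-adjoint. It is the identity on $\fz$, and it preserves each $\ft_a\cap\fg_i$.

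\begin{lemma}\label{lem:angles}
The following hold for almost every $(a,b)\in G^2$.
\begin{enumerate}[label=(\roman*)]
\item On $\ft_a\cap\fz^\perp$, the eigenvalues of $P(a,b)$ are distinct and lie in $(0,1)$.
\item The operators $P(a,ba^j)$, $j\in\ZZ$, act irreducibly on each $\ft_a\cap\fg_i$.
\end{enumerate}
\end{lemma}
\begin{proof}
Condition (i) is Zariski open. So is the condition that finitely many given operators $P(a,ba^j)$ generate $\End(\ft_a\cap\fg_i)$. It therefore suffices to give examples.

Let $a$ generate a dense subgroup of $T$, and put $\ft=\ft_a$. Let $Z=\sum z_\alpha$ be a sum of unit vectors, one from the root plane of each simple root $\alpha$. Put $b=\exp(\varepsilon Z)$. For regular $t\in T$, the centralizer of $bt$ is $\Ad(\kappa)\ft$, where
\[
\kappa=\exp\bigl(\varepsilon(1-\Ad t)^{-1}Z+O(\varepsilon^2)\bigr).
\]
Hence
\[
P(a,bt)=1-\varepsilon^2\sum_{\alpha\ \mathrm{simple}}c_\alpha(t)\,\alpha\otimes\alpha+O(\varepsilon^3),\qquad c_\alpha(t)=|1-t^\alpha|^{-2}.
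\]
The numbers $c_\alpha(t)$ can be chosen independently of each other and arbitrarily large. Taking them of very different orders of magnitude gives (i) for the pair $(a,bt)$, when $\varepsilon$ is small.

For finitely many suitable $t$, the sums above span all the operators $\alpha\otimes\alpha$. These generate each $\End(\ft\cap\fg_i)$, because the Dynkin diagram of $\fg_i$ is connected. So for small $\varepsilon$ the corresponding operators $P(a,bt)$ also generate it. Approximating each $t$ by a power of $a$ gives (ii).
\end{proof}

\begin{lemma}\label{lem:span}
For almost every $\rho$, the subspaces $\iota_\gamma\ft_\gamma$, with $\gamma$ nonseparating, span $E_\rho$.
\end{lemma}
\begin{proof}
Let $R_\CC$ be the irreducible component of $\Hom(\pi,G_\CC)$ in which $R$ is Zariski dense. Consider smooth points $\rho\in R_\CC$ at which every $\rho(\gamma)$ generates a Zariski dense subgroup of a maximal torus. At such a point, let $W_\rho$ be the span of the coboundaries and all twist cocycles. Call $\rho$ \emph{general} if moreover $\dim W_\rho$ is maximal. The set of general points and the spaces $W_\rho$ are preserved by Dehn twists.

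By Lemma \ref{lem:generic}, almost every point of $R$ is general. By ergodicity \cite{PX}, we can choose a general $\rho_0\in R$ whose $\Mod$-orbit is dense in $\cX$. The points that are not general lie in countably many closed subvarieties missing $\rho_0$. So general points are Zariski dense in every irreducible subvariety through $\rho_0$. Finitely many twists and the coboundaries span an algebraic subbundle on a Zariski neighborhood of $\rho_0$. It agrees with $W$ at general points, and we denote it by $W$ too.

Consider the irreducible, conjugation-invariant closed subvarieties $Z\ni\rho_0$ that are generically tangent to $W$. The closure of the conjugacy class of $\rho_0$ is one of them. Take $Z$ of maximal dimension, and fix $\gamma$. Let $\widetilde Z$ be the irreducible variety of pairs $(\rho,z)$, where $\rho\in Z$, the centralizer of $\rho(\gamma)$ is a maximal torus, and $z$ lies in this torus. Put $\Psi(\rho,z)=z\cdot\rho$.

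The pairs $(\rho,\rho(\gamma)^j)$, with $\rho$ general and $T_\rho Z\subset W_\rho$, are Zariski dense in $\widetilde Z$. At such a pair, the image of $d\Psi$ is spanned by $dT_\gamma^j(T_\rho Z)$ and by twist cocycles, so it lies in $W$. Hence the closure of $\Psi(\widetilde Z)$ is generically tangent to $W$. It contains $Z$, so it equals $Z$ by maximality.

Thus $Z$ is invariant under all nonseparating Dehn twists, and these generate $\Mod$. By the choice of $\rho_0$ we get $Z=R_\CC$. So $W$ is the whole tangent space at general points.
\end{proof}

\begin{proposition}\label{prop:gen}
For almost every $\rho$, the Lie algebra $\fh$ generated by the $\tau_\gamma$ contains $\fs_\rho$.
\end{proposition}
\begin{proof}
By Lemma \ref{lem:generic}, we may assume that Lemma \ref{lem:angles} applies to all pairs of curves $\gamma,\delta$ that meet once.

For such a pair, choose orthonormal bases $(x_j)$ of $\ft_\gamma\cap\fz^\perp$ and $(y_j)$ of $\ft_\delta\cap\fz^\perp$ with $\langle x_j,y_l\rangle=c_j\delta_{jl}$. The $c_j^2\in(0,1)$ are the distinct eigenvalues of $P(\rho(\gamma),\rho(\delta))$, and each $x_j$ lies in a simple ideal. Put $v_j=\iota_\gamma x_j$ and $w_j=\iota_\delta y_j$. Then
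\[
\pm\tau_\gamma=\tau_\gamma^0+\sum_jv_j^2,\qquad\pm\tau_\delta=\tau_\delta^0+\sum_jw_j^2,
\]
where $\tau^0_\gamma$ is the transvection $[\gamma]^2$ of $H^1(\Sigma,\RR)$, acting on $E_0$.

By \eqref{eq:pair}, the planes $\langle v_j,w_j\rangle$ are symplectic and mutually orthogonal. So $v_j^2$ and $\tau_\gamma^0$ are eigenvectors of $\ad[\tau_\gamma,\tau_\delta]$. Up to a common sign, the eigenvalues are $2c_j^2$ and $2$. These are distinct, so $v_j^2,\tau_\gamma^0\in\fh$. Likewise $w_j^2\in\fh$. The $\tau_\gamma^0$ generate $\fsp(H^1(\Sigma,\RR))$.

Fix $i\geq1$. Let $U\subset E_i$ be a maximal subspace that contains one of the vectors $v_j$ and satisfies $\Sym^2U\subset\fh$. We claim that
\begin{equation}\label{eq:dich}
v\in E_i,\ v^2\in\fh\quad\Longrightarrow\quad v\in U\ \text{ or }\ \omega(v,U)=0 .
\end{equation}
Indeed, suppose that $u\in U$ and $\omega(v,u)\ne0$. The bracket $[v^2,u^2]$ shows that $vu\in\fh$. The bracket $[v^2,uu']$ then shows that $vu'\in\fh$ for all $u'\in U$. So $\Sym^2(U+\RR v)\subset\fh$, and $v\in U$ by maximality.

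By \eqref{eq:dich}, each plane $\langle v_j,w_j\rangle\subset E_i$ lies in $U$ or is $\omega$-orthogonal to $U$. Hence $\iota_\gamma^{-1}(U)\subset\ft_\gamma\cap\fg_i$ is spanned by eigenvectors of $P(\rho(\gamma),\rho(\delta))$. This holds for every $\delta$ that meets $\gamma$ once. By Lemma \ref{lem:angles}\,(ii), $\iota_\gamma^{-1}(U)$ is either zero or all of $\ft_\gamma\cap\fg_i$. In the second case the planes $\langle v_j,w_j\rangle\subset E_i$ lie in $U$, so the second case also holds for $\delta$.

Any two nonseparating curves are joined by a chain in which consecutive curves meet once \cite[Ch.~4]{FM}. So $U$ contains $\iota_\gamma(\ft_\gamma\cap\fg_i)$ for all $\gamma$. Lemma \ref{lem:span} gives $U=E_i$, that is, $\fsp(E_i)\subset\fh$.
\end{proof}

A subgroup of finite index contains a nontrivial power of each Dehn twist. Lemma \ref{lem:shear} and Proposition \ref{prop:gen} therefore give the following.
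\begin{theorem}\label{thm:hull}
Let $U\subset E^{\otimes k}$ be a measurable subbundle over $\cX$ that is invariant under a subgroup of finite index in $\Mod$. Then $\fs_\rho U_\rho\subset U_\rho$ for almost every $\rho$.
\end{theorem}

\subsection{The conjectures of Goldman and Andersen}
For an invariant symmetric bilinear form $B$ on $\fg$, let $\omega_B$ be the $2$-form on $\cX$ given by the cup product with coefficient pairing $B$.

\begin{corollary}\label{cor:goldman}
The algebra of $\Mod$-invariant measurable differential forms on $\cX$ is generated by the $\omega_B$. If $\dim\fz\le1$, every differential operator on $C^\infty(\cX)$ that commutes with $\Mod$ is a scalar.
\end{corollary}
\begin{proof}
An invariant tensor field spans an invariant subbundle of rank at most one. Since $\fs_\rho$ is semisimple, Theorem \ref{thm:hull} shows that $\fs_\rho$ annihilates the tensor almost everywhere.

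By the first fundamental theorem for the symplectic group, the $\fs_\rho$-invariants in $\Lambda^\bullet E_\rho^*$ are generated in degree two. In degree two they are the forms $\omega_B$. The relations among these forms do not depend on $\rho$. So an invariant form can be written in a fixed basis of monomials in the $\omega_B$. Its coefficients are invariant functions, hence constant by ergodicity.

The principal symbol of an invariant operator of order $k\ge1$ is an invariant section of $\Sym^kE$. If $\dim\fz\le1$, the group with Lie algebra $\fs_\rho$ has an open orbit in $E_\rho^*$, so the symbol vanishes. Thus the operator is multiplication by an invariant function, which is constant.
\end{proof}

The hypothesis on the center cannot be dropped.
\begin{example}\label{ex:center}
Twisting by central characters gives commuting vector fields $\partial_u$ on $\cX$, for $u\in H^1(\Sigma,\RR)\otimes\fz$. The assignment $u\mapsto\partial_u$ is $\Mod$-equivariant. Let $(e_j,f_j)$ be a symplectic basis of $H^1(\Sigma,\RR)$, and let $z,z'\in\fz$ be linearly independent. Then
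\[
\sum_j\bigl(\partial_{e_j\otimes z}\partial_{f_j\otimes z'}-\partial_{f_j\otimes z}\partial_{e_j\otimes z'}\bigr)
\]
is an invariant operator of order two.
\end{example}

\section{Invariant tensors along Teichm\"uller discs}\label{sec:discs}
In this section $G$ is simple and $m$ is the Masur--Veech measure. Then $m_Y$ is smooth and has full support. We first separate the summand $\RR^2$ from the other bundles. We then use it to rule out any dependence on $q$.

\begin{lemma}\label{lem:taut}
Let $F=\RR^2\oplus N\oplus H_0\oplus E$. For almost every $y$, the algebra $\fm_y^F$ contains $\mathfrak{sl}_2(\RR)$, acting on $\RR^2$ in the standard way and by zero on the other summands.
\end{lemma}
\begin{proof}
Let $S$ be $S_1$ or $S_2$. By \eqref{eq:harm}, $\fm_y^F$ contains $JS$ and $[S,JS]=-2JS^2$. For odd $j$ we have $(\ad JS^2)^2S^j=-4S^{j+4}$. Hence $S^{4j+1}\in\fm^F_y$ for all $j\ge0$. By Lemmas \ref{lem:generic} and \ref{lem:norm}, $S_i^{4j+1}$ converges to $\xi_i\oplus0\oplus0\oplus0$ as $j\to\infty$. The two limits generate $\mathfrak{sl}_2(\RR)$.
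\end{proof}

\begin{proposition}\label{prop:flat}
Let $U\subset E^{\otimes k}$ be a smooth subbundle over an open subset of $\widetilde\cQ\times\cX$. Suppose that this subset and $U$ are invariant under $\Gamma\times\SL_2(\RR)$. Then $U_{q,\rho}\subset E_\rho^{\otimes k}$ is locally independent of $q$.
\end{proposition}
\begin{proof}
Extend $U$ to differentials of any area by scaling. In period coordinates, the tangent bundle of the stratum is $H_{\mathrm{rel}}\otimes\RR^2$. The group $\SL_2(\RR)$ acts by flat transport on the first factor and by the standard action on the second.

Let $L=\Lambda^jU$ be the Pl\"ucker line of $U$ in $\mathbb W=\Lambda^j(E^{\otimes k})$. Its derivative in $q$ is an invariant continuous tensor
\[
\beta:H_{\mathrm{rel}}\otimes\RR^2\to\Hom(L,\mathbb W/L).
\]
We must show that $\beta=0$.

First restrict $\beta$ to $N\otimes\RR^2$. Let $\widehat U\subset\Hom(N\otimes\RR^2,\mathbb W)$ consist of the maps whose reduction modulo $L$ is $\beta(\cdot)(l)$ for some $l\in L$. Both $\widehat U$ and $U':=\Hom(N\otimes\RR^2,L)$ are invariant measurable subbundles of a tensor bundle of $F$. By Theorem \ref{thm:higgs} and Lemma \ref{lem:taut}, they are preserved almost everywhere by $\mathfrak{sl}_2(\RR)$ acting on $\RR^2$ alone.

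The quotient $\widehat U/U'$ has dimension at most one. It is a submodule of $\Hom(N\otimes\RR^2,\mathbb W/L)$, which is a sum of copies of the standard representation. So the quotient is zero. By continuity, $\beta$ vanishes on $N\otimes\RR^2$ everywhere.

The tensor $\beta$ also vanishes on $\langle dx,dy\rangle\otimes\RR^2$, which is the tangent space to the $\GL_2^+(\RR)$-orbit. It therefore descends to $H_0\otimes\RR^2$. The same argument, with $H_0$ in place of $N$, gives $\beta=0$.
\end{proof}

\begin{theorem}\label{thm:generate}
If $\Gamma$ has finite index in $\Mod$, then $\fm_{q,\rho}=\fsp(E_\rho)$ almost everywhere.
\end{theorem}
\begin{proof}
The spaces $\fm_{q,\rho}$ are spanned by real-analytic sections over the connected manifold $\widetilde\cQ\times\cX$, namely the iterated brackets of the $S_i(Aq,\rho)$. So $\dim\fm$ is maximal on an invariant open set $O$ of full measure. Over $O$, $\fm$ is a smooth invariant subbundle of $\End E\cong E^{\otimes2}$.

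Let $(q,\rho)\in O$. By Proposition \ref{prop:flat}, $S_i(q',\rho)\in\fm_{q,\rho}$ for all $q'$ near $q$. By analyticity the same holds for all $q'\in\widetilde\cQ$. Hence $\fm_{q,\rho}$ equals the Lie algebra $\mathfrak n_\rho$ generated by all the $S_i(q',\rho)$.

The family $\mathfrak n$ is a $\Gamma$-invariant measurable subbundle over $\cX$, of constant rank almost everywhere. By Theorem \ref{thm:hull}, $\mathfrak n_\rho$ is an ideal of the simple Lie algebra $\fsp(E_\rho)$. It is nonzero, since $S_1\neq0$ almost everywhere by the proof of Proposition \ref{prop:positive}. So it is all of $\fsp(E_\rho)$.
\end{proof}

\section{Lyapunov exponents}\label{sec:lyap}
We prove a simplicity criterion for cocycles over measure-preserving actions. We then apply it to $\Mod$ and to $\SL_2(\RR)$.

\subsection{A criterion}
In this subsection, $\Lambda$ is a countable group and $\mu$ is a probability measure whose support generates $\Lambda$ as a semigroup. The group acts on a standard probability space $(Y,m)$, preserving $m$. It also acts on a measurable symplectic bundle $E\to Y$ of rank $2n$ with a compatible metric. We assume that
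\[
\sum_s\mu(s)\int\log\|s|_{E_y}\|\,dm<\infty ,
\]
and we trivialize $E$ by unitary frames.

\begin{definition}
The bundle $E$ is \emph{full} if every invariant measurable subbundle of every $E^{\otimes k}$ is preserved by $\Sp(E_y)$ at almost every $y$.
\end{definition}
Assume that $E$ is full. Then an invariant measurable family of real algebraic cones in a tensor bundle is also preserved by $\Sp(E_y)$, as we see from the homogeneous parts of its ideal. We also use the following observation. If finite sets, or subspaces, satisfy $F_y\subset sF_{s^{-1}y}$ for all $s$ in the support of $\mu$, then the family is invariant. Indeed, the cardinalities or dimensions of the two sides have the same distribution.

Fix $1\le k\le n$, and let $V$ be the primitive part of $\Lambda^kE$. It is an irreducible representation of the symplectic group, in which a regular diagonal element has a simple dominant eigenvalue. Call a measure on a projective space \emph{proper} if it gives no mass to any proper projective subspace.

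\begin{lemma}\label{lem:proper}
There is a measurable family of proper probability measures $\eta_y$ on $\PP(V_y)$ with $\eta_y=\sum_s\mu(s)\,s_*\eta_{s^{-1}y}$.
\end{lemma}
\begin{proof}
A family satisfying the equation exists by the Markov--Kakutani theorem. Suppose that it is not proper, and let $d<\dim V$ be the least dimension of a subspace that is charged on a set of positive measure. Let $c(y)$ be the largest mass of a $d$-dimensional subspace. Where $c(y)>0$, it is attained on a finite set $F_y$ of subspaces.

We have $c(y)\le\sum\mu(s)c(s^{-1}y)$, and equality holds because the two sides have the same integral. So $c$ is invariant, and $F_y\subset sF_{s^{-1}y}$. Thus $F$ is invariant. By fullness, the connected group $\Sp(E_y)$ preserves each member of $F_y$. This contradicts irreducibility.
\end{proof}

Let $\sigma=(s_1,s_2,\dots)$ be independent with law $\mu$, and let $\sigma^+$ be the shifted sequence. Put $y_j=(s_1\cdots s_j)^{-1}y$ and $A_j=s_1\cdots s_j:V_{y_j}\to V_y$.

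\begin{lemma}\label{lem:line}
There is a measurable line $L(\sigma,y)\subset V_y$ with law $\eta_y$ such that $L(\sigma,y)=s_1L(\sigma^+,y_1)$. Moreover, there are sets $K\subset Y$ of measure arbitrarily close to one with the following property. Almost surely, every limit point of $A_j/\|A_j\|$ along indices with $y_j\in K$ has image $L(\sigma,y)$.
\end{lemma}
\begin{proof}
Put $\eta_{s,y}=s_*\eta_{s^{-1}y}$. The measures $(A_j)_*\eta_{y_j}$ form a bounded martingale. They converge to a measure $\eta^\sigma_y$ with mean $\eta_y$, and $\eta^\sigma_y=(s_1)_*\eta^{\sigma^+}_{y_1}$. The increments of the martingale over any fixed number of steps are square summable. Hence also $(A_j)_*\eta_{s,y_j}\to\eta_y^\sigma$ almost surely, for every $s\in\Lambda$.

By Lusin's theorem, take a compact set $K$ on which all the maps $y\mapsto\eta_{s,y}$ are continuous with proper values. For almost every $(\sigma,y)$ with $y\in K$, we have $y_j\in K$ infinitely often. Let $A$ be a limit point of $A_j/\|A_j\|$ along such indices. We may assume that $y_j\to z\in K$, and then
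\begin{equation}\label{eq:limit}
A_*\eta_{s,z}=\eta^\sigma_y\qquad\text{for all }s\in\Lambda .
\end{equation}
So the support of $\eta_y^\sigma$ spans $L(\sigma,y):=\operatorname{im}A$, and $\eta_y^\sigma$ is proper in $\PP(L(\sigma,y))$. It remains to prove that $r:=\dim L$ equals one.

The function $r$ is invariant under $(\sigma,y)\mapsto(\sigma^+,y_1)$. By the random ergodic theorem \cite{Kak}, it is a $\Lambda$-invariant function of $y$ alone. So we may assume that it is constant.

A proper measure $\eta$ on $\PP(L)$ determines an inner product on $L$, up to scale. It is the unique minimizer of $Q\mapsto\int\log(Q(v)/|v|^2)\,d\eta-\frac1r\log\det Q$ \cite{Tyl}. Let $b(\sigma,y)\in\PP(\Sym^2V_y)$ be the tensor dual to the inner product of $\eta^\sigma_y$. It has rank $r$, and $b(\sigma,y)=s_1b(\sigma^+,y_1)$.

Let $I_y$ be the homogeneous ideal of polynomials that vanish at $b(\sigma,y)$ for almost every $\sigma$. Then $I_y\subset sI_{s^{-1}y}$ for $s$ in the support of $\mu$, so $I$ is invariant. By fullness, its zero set $Z_y$ is preserved by $\Sp(E_y)$. Now shrink $K$ so that all the almost sure statements above hold at each of its points.

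In \eqref{eq:limit}, take $s=s_1'\cdots s_j'$ for a new random sequence $\sigma'$, and let $j\to\infty$. Since $\eta_z$ gives no mass to $\ker A$, neither does $\eta_z^{\sigma'}$ for almost every $\sigma'$. We obtain $A_*\eta_z^{\sigma'}=\eta_y^\sigma$. Thus $A$ maps $L(\sigma',z)$ isomorphically onto $L(\sigma,y)$, preserving the inner products up to scale.

Let $Q\ne0$ be the semidefinite form on $V_z$ obtained by pulling back the inner product of $L(\sigma,y)$ under $A$. We have shown that $b=b(\sigma',z)$ satisfies $bQb\in\RR b$ for almost every $\sigma'$. This condition is algebraic, so it holds on all of $Z_z$.

Fix one such $\sigma'$ with $b(\sigma',z)\in Z_z$. For every $M\in\Sp(E_z)$, the restriction of $M^*Q$ to $L(\sigma',z)$ is then a multiple of the inner product. The same holds for limits of scalar multiples of such $M$. By irreducibility and the dominant eigenvalue, these limits include an operator $e\otimes f$ of rank one with $Q(e)\neq0$ and $f|_{L(\sigma',z)}\ne0$. So the inner product has rank one, and $r=1$.
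\end{proof}

\begin{proposition}\label{prop:criterion}
If $E$ is full, the Lyapunov exponents of $B_j=s_j\cdots s_1$ on $E_y$ are almost surely simple and nonzero.
\end{proposition}
\begin{proof}
Let $\lambda_1\ge\dots\ge\lambda_n\ge\lambda_{n+1}=-\lambda_n$ be the first $n+1$ exponents. If $\lambda_k=\lambda_{k+1}$, then the top exponent of $V$ is multiple. So it suffices to show that this top exponent is simple, for each $k\le n$.

Work with two-sided sequences $(s_j)_{j\in\ZZ}$. Lemma \ref{lem:line}, applied to $(s_0,s_{-1},\dots)$, gives an equivariant line $L^-\subset V_y$ that depends on the past. Applied to the reflected measure and to $(s_1^{-1},s_2^{-1},\dots)$, it gives an equivariant line $L^+$ that depends on the future.

Let $V'\subset V_y$ be the annihilator of $L^+$ for the invariant bilinear form on $V$. Since $L^-$ is independent of $V'$ and has a proper law, $V_y=L^-\oplus V'$ almost surely. The map $B_j$ is the adjoint of $B_j^{-1}$ for this form. So along the times when $s_j\cdots s_1y\in K$, every limit point of $B_j/\|B_j\|$ has kernel $V'$. Along these times,
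\begin{equation}\label{eq:ratio}
\|B_j|_{V'}\|\big/\|B_j|_{L^-}\|\longrightarrow0 .
\end{equation}

In particular, $L^-$ carries the top exponent. Suppose that $V'$ carries it too on a set of positive measure, and let $V''\subset V'$ be the corresponding Oseledets subbundle. Then
\[
\frac1{\dim V''}\log|\det(B_j|_{V''})|-\log\|B_j|_{L^-}\|
\]
is an integrable additive cocycle with mean zero on ergodic components. By Atkinson's theorem \cite{Atk}, it returns arbitrarily close to zero at infinitely many return times to $K$. This contradicts \eqref{eq:ratio}.
\end{proof}

\subsection{Random walks and the Teichm\"uller flow}
We return to $E=T\cX$, with $G$ simple.

\begin{theorem}\label{thm:walk}
Let $\mu$ be a probability measure on $\Mod$ whose support generates a subgroup of finite index as a semigroup. Suppose that $\sum_f\mu(f)\,d(C,fC)<\infty$, where $C$ is a point of Teichm\"uller space and $d$ is the Teichm\"uller distance. Then the exponents of the $\mu$-random walk on $T\cX$, for the Hodge metric of $C$, are almost surely simple and nonzero.
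\end{theorem}
\begin{proof}
By Lemma \ref{lem:norm}, the derivative of $f$ has norm at most $e^{d(C,fC)}$ at every $\rho$. So the cocycle is integrable. It is full by Theorem \ref{thm:hull}, and Proposition \ref{prop:criterion} applies.
\end{proof}

\begin{theorem}\label{thm:flow}
Let $m$ be the Masur--Veech measure on a component $\cQ$ whose monodromy group has finite index in $\Mod$. Then $1>\chi_1>\dots>\chi_n>0$ almost everywhere on $Y$.
\end{theorem}
\begin{proof}
Let $\Lambda\subset\SL_2(\RR)$ be a finitely generated dense subgroup, and let $\mu$ be uniform on a finite symmetric generating set. The action of $\SL_2(\RR)$ on measurable subbundles of $E^{\otimes k}\to Y$ is continuous for convergence in measure. So every $\Lambda$-invariant subbundle is $\SL_2(\RR)$-invariant. By Theorems \ref{thm:higgs} and \ref{thm:generate}, $E$ is full. Proposition \ref{prop:criterion} shows that the exponents of the $\mu$-random walk on $E$ are simple and nonzero.

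Write $s_j\cdots s_1=\kappa_ja_{t_j}\kappa_j'$ with $\kappa_j,\kappa_j'\in\SO(2)$ and $t_j\ge0$. By Furstenberg's theorem, $t_j/j$ converges almost surely to a constant $\ell>0$. Rotations preserve $m_Y$ and the Hodge metric, and the $\chi_i$ are $\SL_2(\RR)$-invariant by the Mautner phenomenon. Hence the logarithms of the singular values of $s_j\cdots s_1$ on $E_y$, divided by $j$, converge in measure to the numbers $\pm\ell\chi_i(y)$. So the exponents of the walk are $\pm\ell\chi_i$, and $\chi_1>\dots>\chi_n>0$.

Finally, $\chi_1$ is at most the Birkhoff average of $\|S_1\|$ along $a_t$. This average is less than one by Lemma \ref{lem:norm}.
\end{proof}

\end{document}
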